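\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemm}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\theoremstyle{remark}
\newtheorem*{Rmk}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\GV}{\operatorname{GV}}
\newcommand{\Var}{\operatorname{Var}}
\def\eps{\epsilon}

\begin{document}

\title{The Godbillon--Vey Number of an Anosov Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak stable foliation of a three-dimensional Anosov flow is usually
too rough for the known definitions of the Godbillon--Vey number, unless
the flow is pinched. We show that the number exists for every smooth
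Anosov flow. A pinched flow is a critical point of it exactly when the
foliation is transversely projective. Its value alone detects nothing:
all real values occur near every Anosov flow, and the maximum principle
of Mitsumatsu, Hurder and Katok fails for Finsler metrics.
\end{abstract}

\maketitle

\section{Introduction}

The Godbillon--Vey number \cite{GV} is defined for $C^2$ foliations,
while the weak foliations of an Anosov flow on a $3$-manifold are $C^1$
and seldom $C^2$. Hurder and Katok \cite{HK} extended the number to
foliations of class $C^{1+\alpha}$, $\alpha>1/2$. This covers all volume
preserving Anosov flows. For the geodesic flow of a negatively curved
surface $S$, they and Mitsumatsu \cite{Mi} obtained
\begin{equation}\label{e.mit}
\GV=4\pi^2\chi(S)-3\int (Vk)^2 ,
\end{equation}
where $k$ is the curvature of the horocycles and $V$ is the vertical
derivative. Thus $\GV$ is maximal exactly in constant curvature.
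Paternain \cite{Pa} proved a formula of this kind for magnetic flows and
thermostats, again assuming $\alpha>1/2$, and used it to decide which of
them have smooth foliations. Foulon and Hasselblatt \cite{FH} studied
related invariants of contact flows, including geodesic flows of Finsler
surfaces.

Two questions are left open by these works. The first is whether every
Anosov flow has a Godbillon--Vey number. Strongly dissipative flows
generally have $\alpha<1/2$ \cite{Has}, and for general foliations there
is no continuous extension below $1/2$ \cite{Ts}. The second is whether
the number recognizes the algebraic foliations among Anosov foliations at
large, as it does in the families above. We answer the first question
affirmatively. The answer to the second is that the value of the number
does not recognize them, but, for pinched flows, its first variation does.
The next section gives the precise statements.

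\section{Statements of Results}\label{s.results}

Let $M$ be a closed, connected, oriented $3$-manifold. Let $X$ be a
$C^\infty$ Anosov vector field on $M$, with flow $\varphi_t$ and splitting
$E^s\oplus\mathbb RX\oplus E^u$. Transitivity is not assumed. We write
$\F$ and $\F^u$ for the weak stable and weak unstable foliations, and we
suppose that $\F$ is transversely oriented. (Otherwise the form $\omega$
below is defined up to sign, and the formulas are even in $\omega$.)

Choose a smooth vector field $Y$ transverse to $\F$, and a smooth $1$-form
$\sigma$ with $\sigma(X)=1$. Let $\omega$ be the $1$-form with kernel
$T\F$ and $\omega(Y)=1$. It is $C^1$. Set
\begin{equation}\label{e.eta}
\eta=-L_Y\omega,\qquad r=\eta(X)=\omega([Y,X]).
\end{equation}
Then $d\omega=\eta\wedge\omega$ and $L_X\omega=r\omega$. The form $\eta$
is continuous, and the expansion rate $r$ is $C^1$. For $a\in C^1(M)$
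define a continuous $1$-form $\theta_a$ by $\theta_a(X)=a$ and
\begin{equation}\label{e.theta}
\begin{aligned}
\theta_a(v)&=-\int_0^\infty da(D\varphi_tv)\,dt &&(v\in E^s),\\
\theta_a(v)&=\int_{-\infty}^0 da(D\varphi_tv)\,dt &&(v\in E^u).
\end{aligned}
\end{equation}
We abbreviate $\theta_r$ to $\theta$. A \emph{regularization} $\zeta_\eps$
of a form $\zeta$ is obtained by cutting $\zeta$ with a partition of unity
and convolving its coefficients, in charts, with a smooth approximate
identity.

\begin{ThmA}
For every Anosov flow the limit
$$\GV(\F)=\lim_{\eps\to0}\int_M\eta_\eps\wedge d\eta_\eps$$
exists. It depends neither on $Y$ nor on the regularization, and it equals
the Hurder--Katok number when $T\F$ is $C^{1+\alpha}$, $\alpha>1/2$.
It is given by
\begin{equation}\label{e.gv}
\GV(\F)=\int_M\theta\wedge d(r\sigma),
\end{equation}
and it is continuous in smooth families of flows. If $X$ preserves a
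smooth volume, then $\GV(\F)=\GV(\F^u)$.
\end{ThmA}

The limit involves only the foliation. The flow is what makes it converge.

Let $\lambda^s(p)$ and $\lambda^u(p)$ be the norms of $D_p\varphi_T$ on
$E^s$ and $E^u$. We call $X$ \emph{$\alpha$-pinched}, $0<\alpha<1$, if for
some $T>0$
\begin{equation}\label{e.pinch}
\lambda^s(p)\,\lambda^u(p)^\alpha<1<\lambda^s(p)^\alpha\,\lambda^u(p)
\qquad\text{for all }p\in M,
\end{equation}
and \emph{pinched} if this holds for some $\alpha>1/2$. The condition is
$C^1$ open, and every volume preserving Anosov flow satisfies it. Let $U$
be the section of $E^u$ with $\omega(U)=1$, and put
$$\mathcal Du=Uu-\theta(U)\,u .$$
The foliation $\F$ is \emph{transversely projective} if it is defined by
local $C^1$ submersions to $\mathbb R$ that differ by M\"obius maps.

\begin{ThmB}
Let $X$ be pinched. In any smooth family $X_\tau$ with $X_0=X$, the number
$\GV(\F_\tau)$ is a $C^1$ function of $\tau$ near $0$, and
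\begin{equation}\label{e.var}
\frac{d}{d\tau}\Big|_{\tau=0}\GV(\F_\tau)
=2\int_M \mathcal D\big(\omega(\dot X)\big)\;\sigma\wedge d\theta .
\end{equation}
This derivative vanishes for all smooth families through $X$ if and only
if $\F$ is transversely projective.
\end{ThmB}

The integral pairs a H\"older function with a distribution; see
Section~\ref{s.variation}. We do not prove differentiability without
pinching.

Barbot \cite{Ba} showed that an Anosov flow with transversely projective
$\F$ is, up to finite covers and orbit equivalence, a suspension or a
geodesic flow. So on a hyperbolic $3$-manifold, for instance, no pinched
flow is critical. On the other hand, Ghys \cite[Th\'eor\`eme 4.1]{Gh}
showed that $\F$ is transversely projective whenever it is $C^{1,1}$.
Within the class of smooth foliations, it is known that a projective
structure makes $\GV$ rigid \cite{BG,Ma,As}. Theorem B extends the
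infinitesimal form of this rigidity to deformations that leave the smooth
class, and supplies a converse.

We turn to the values of $\GV$.

\begin{ThmC}
Every $C^1$ neighborhood of an Anosov vector field $X$ contains smooth
Anosov vector fields with any prescribed real value of $\GV$. If $X$
preserves a smooth volume, they can be chosen to preserve it. If $X$ is a
Reeb field, they can be chosen to be time changes of Reeb fields.
\end{ThmC}

By structural stability, all these values occur in a single topological
conjugacy class of foliations. The last theorem shows that the rigidity
contained in \eqref{e.mit} is lost even under $C^\infty$ small
perturbations of the geometry. We orient the unit tangent bundle as in
\eqref{e.mit}, so that hyperbolic metrics have $\GV=4\pi^2\chi(S)$.

\begin{ThmD}
Let $S$ be a closed oriented hyperbolic surface. Its metric is a
nondegenerate saddle point of $\GV$ in a two-parameter family of reversible
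Finsler metrics. Arbitrarily $C^\infty$ close to it there are reversible
Finsler metrics of negative flag curvature with $\GV>4\pi^2\chi(S)$. There
are also such metrics with $\GV=4\pi^2\chi(S)$ whose weak stable foliation
is not transversely projective, and hence not $C^{1,1}$.
\end{ThmD}

The increasing direction comes from a holomorphic quartic differential.
Paternain's formula for thermostats \cite[\S3]{Pa} already contains terms
of the opposite sign in Fourier degrees at least three.

\section{A Pairing Along a Flow}\label{s.pairing}

The integral $\int\zeta\wedge d\zeta'$ makes sense for rough forms as soon
as they have some differentiability tied to one vector field. Hyperbolicity
plays no role in this section.

Let $\A$ be the space of continuous $1$-forms $\zeta$ such that $\zeta(X)$
is $C^1$ and the distribution $L_X\zeta$ is continuous. The last condition
says that $t\mapsto\varphi_t^*\zeta$ is $C^1$ in the uniform norm. Give
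$\A$ the norm
$\norm{\zeta}_{C^0}+\norm{\zeta(X)}_{C^1}+\norm{L_X\zeta}_{C^0}$. For
$\zeta\in\A$ the form $i_Xd\zeta=L_X\zeta-d(\zeta(X))$ is continuous.

\begin{Lemm}\label{l.fried}
If $\zeta\in\A$, then $\zeta_\eps\to\zeta$ in $\A$.
\end{Lemm}

\begin{proof}
Multiplication by a smooth function preserves $\A$, so we may work in one
chart. If $f$ is continuous with compact support and $h$ is smooth, then
\begin{equation}\label{e.fried}
hf_\eps-(hf)_\eps\to0\quad\text{in }C^1 .
\end{equation}
This is Friedrichs' lemma: the $C^1$ norm of the left side is at most
$C\norm{f}_{C^0}$, uniformly in $\eps$, and it tends to zero when $f$ is
smooth. Take for $f$ the coefficients of $\zeta$ and for $h$ those of $X$.
We get $\zeta_\eps(X)-(\zeta(X))_\eps\to0$ in $C^1$. Since
$Xf=\sum_j\partial_j(X^jf)-(\operatorname{div}X)f$, we also get
$L_X\zeta_\eps-(L_X\zeta)_\eps\to0$ in $C^0$.
\end{proof}

\begin{Prop}\label{p.pairing}
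The formula
\begin{equation}\label{e.pair}
\langle\zeta,\zeta'\rangle
=\int_M\zeta'\wedge d\big(\zeta(X)\sigma\big)
-\sigma\wedge\zeta\wedge i_Xd\zeta'
\end{equation}
defines a continuous symmetric bilinear form on $\A$, and
$$\langle\zeta,\zeta'\rangle
=\lim_{\eps\to0}\int_M\zeta_\eps\wedge d\zeta'_\eps .$$
\end{Prop}

\begin{proof}
Continuity is clear. Every $3$-form $\Omega$ equals
$\sigma\wedge i_X\Omega$. So for smooth forms
$$\zeta\wedge d\zeta'
=\zeta(X)\,\sigma\wedge d\zeta'-\sigma\wedge\zeta\wedge i_Xd\zeta' .$$
Integrating the first term by parts gives
$\int\zeta\wedge d\zeta'=\langle\zeta,\zeta'\rangle$, and the left side is
symmetric. Now apply Lemma~\ref{l.fried}.
\end{proof}

\section{A Dynamical Formula for $\GV$: Proof of Theorem A}\label{s.A}

We first record the regularity of the weak bundles. It is a consequence of
the pointwise $C^r$ Section Theorem \cite{HPS,Has}: an invariant section of
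a smooth fiber contraction is $C^r$ if, at each point, the fiber
contraction rate times the $r$-th power of the norm of the inverse
derivative of the base map is less than one. As in \cite{PSW}, we make the
parameter a neutral direction of a single map.

\begin{Lemm}\label{l.reg}
Let $X_\tau$ be a smooth family of Anosov vector fields.
\begin{itemize}
\item[(a)] $T\F_\tau$ and $T\F^u_\tau$ are $C^1$ functions of $(\tau,p)$.
If $X_0$ is $\alpha$-pinched, they are $C^{1+\alpha}$ for $\tau$ near $0$.
\item[(b)] For $X'$ in a $C^1$ neighborhood of $X$, the $C^1$ norm of its
weak stable plane field is at most $C(1+\norm{X'}_{C^2})$.
\end{itemize}
\end{Lemm}

\begin{proof}
Let $(\tau,p)\mapsto(\tau,\varphi^\tau_Tp)$ act on the lines in the smooth
bundle $TM/\mathbb RX_\tau$. At the line given by $T\F^u_\tau$, the fiber
contraction is at most $C\lambda^s/\lambda^u$. The inverse derivative of
the base map has norm at most $C/\lambda^s$, since differentiating in
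$\tau$ only adds a geometric sum. Here $C$ is independent of $T$. For large
$T$, the condition for $r=1$ holds because $1/\lambda^u$ is small, and the
condition for $r=1+\alpha$ follows from the second inequality in
\eqref{e.pinch}. Reversing time treats $T\F_\tau$. The derivative of the
section solves a uniformly contracting linear equation, whose inhomogeneous
term is bounded by a constant times one plus the $C^2$ norm of the time-$T$
map. This gives (b).
\end{proof}

Forms like $\theta_a$ are familiar from the correspondence between cocycles
and invariant $2$-forms; see Hamenst\"adt \cite{Ham}.

\begin{Lemm}\label{l.theta}
\begin{itemize}
\item[(a)] $\theta_a$ is the unique continuous $1$-form with
$\theta_a(X)=a$ and $L_X\theta_a=da$. Thus $\theta_a\in\A$ and
$i_Xd\theta_a=0$.
\item[(b)] If $w$ and $Xw$ are $C^1$, then $\theta_{Xw}=dw$, and
$\langle\zeta,dw\rangle=0$ for all $\zeta\in\A$.
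\item[(c)] Let $\omega'$ be a $C^1$ form defining $\F$ or $\F^u$, with
$L_X\omega'=a\omega'$ and $a\in C^1$. Then
$d\omega'=\theta_a\wedge\omega'$.
\end{itemize}
\end{Lemm}

\begin{proof}
Put $a_t=\int_0^ta\circ\varphi_{t'}\,dt'$. Evaluating \eqref{e.theta} on
the three invariant bundles gives $\varphi_t^*\theta_a-\theta_a=da_t$. The
difference of two solutions is invariant and kills $X$, so it also kills
$E^s$ and $E^u$. This proves (a). Uniqueness gives $\theta_{Xw}=dw$, and
$\langle\zeta,dw\rangle=\int dw\wedge d(\zeta(X)\sigma)=0$ by Stokes'
theorem.

For (c), write $d\omega'=\eta'\wedge\omega'$ with $\eta'$ continuous. Then
$\eta'(X)=a$. Applying $d$ to $\varphi_t^*\omega'=e^{a_t}\omega'$ gives
$$(\varphi_t^*\eta'-\eta'-da_t)\wedge\omega'=0 .$$
So the restriction of $\eta'-\theta_a$ to $\ker\omega'$ is invariant and
kills $X$. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem A]
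By \eqref{e.eta}, $\eta(X)$ is $C^1$. Also
$$L_X\eta=-L_Y(r\omega)-L_{[X,Y]}\omega$$
is continuous. Hence $\eta\in\A$. By Proposition~\ref{p.pairing} the limit
exists and equals $\langle\eta,\eta\rangle$, whatever the regularization.

By Lemma~\ref{l.theta}(c), the form $\nu=\eta-\theta\in\A$ is a multiple of
$\omega$. So is $\varphi_t^*\nu$, and hence so is $i_Xd\nu=L_X\nu$. Since
$\nu(X)=0$, formula \eqref{e.pair} gives
$\langle\nu,\nu\rangle=\langle\nu,\theta\rangle=0$. Therefore
$$\langle\eta,\eta\rangle=\langle\theta,\theta\rangle
=\int_M\theta\wedge d(r\sigma).$$

Suppose $\pm e^w\omega$ is another $C^1$ defining form with $C^1$ expansion
rate, for example the one obtained from another $Y$. Its rate is $r+Xw$. By
Lemma~\ref{l.theta}(b), $\theta$ changes by $dw$, and
$\langle\theta,\theta\rangle$ does not change.

If $\eta$ is $C^\alpha$ with $\alpha>1/2$, then $\eta_\eps\to\eta$ in
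$C^\beta$ for $1/2<\beta<\alpha$. The Hurder--Katok number is the extension
of $\int\eta\wedge d\eta$ by continuity in these norms, so it equals our
limit.

In a smooth family, $r$ varies continuously in $C^1$ by Lemma~\ref{l.reg}.
The integrals \eqref{e.theta} converge uniformly, so $\theta$ varies
continuously in $C^0$. Hence \eqref{e.gv} is continuous.

Finally, let $\mu$ be an invariant volume form. Scale a $C^1$ defining form
$\omega^u$ of $\F^u$ so that $\omega\wedge\omega^u=i_X\mu$. Then
$L_X\omega^u=-r\omega^u$. What we have proved applies equally to $\F^u$,
and gives
$\GV(\F^u)=\langle\theta_{-r},\theta_{-r}\rangle=\GV(\F)$.
\end{proof}

\section{The First Variation}\label{s.variation}

In this section and the next, $X$ is $\alpha$-pinched and
$1/2<\beta<\alpha$. Let $C^{\alpha-1}$ denote the distributions that are
locally sums of $C^\alpha$ functions and their first derivatives. We use
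three standard facts \cite{Yo,BCD}.
\begin{itemize}
\item The form $\int\zeta\wedge d\zeta'$ is bounded in the $C^\beta$ norms.
It thus extends to a symmetric pairing of $C^\alpha$ forms. On
$\A\cap C^\alpha$ this is the pairing \eqref{e.pair}, because
regularizations converge in both senses.
\item Multiplication extends to a bounded map
$C^\alpha\times C^{\alpha-1}\to C^{\alpha-1}$, and likewise with $\beta$ in
place of $\alpha$.
\item In one variable, $fk'$ is the derivative of the Young integral
$\int_0^yf\,dk$. This integral obeys the chain rule, and its $C^\alpha$
norm is at most $C\norm{f}_{C^\alpha}\norm{k}_{C^\alpha}$.
\end{itemize}

\begin{Lemm}\label{l.holder}
We have $\norm{\theta_a}_{C^\alpha}\le C\norm{a}_{C^{1+\alpha}}$, locally
uniformly in smooth families of flows. The bundle $E^u$ is $C^\alpha$.
\end{Lemm}

\begin{proof}
Let $\omega^u$ define $\F^u$, with rate $r^u$, as in \eqref{e.eta}. By
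Lemma~\ref{l.reg}, the forms $\omega,\omega^u$ and their rates are
$C^{1+\alpha}$. Write $\theta_a-a\sigma=\psi\omega+\psi^u\omega^u$. The Lie
derivative of this form is $-i_Xd(a\sigma)$, which is $C^\alpha$. So
$$(X+r)\psi=b,\qquad (X+r^u)\psi^u=b^u ,$$
where $b$ and $b^u$ have $C^\alpha$ norm at most
$C\norm{a}_{C^{1+\alpha}}$. The first equation makes $\psi$ the invariant
section of an affine contraction over $\varphi_T$, with rate
$C/\lambda^u$. The second makes $\psi^u$ the invariant section of an affine
contraction over $\varphi_{-T}$, with rate $C\lambda^s$. The inequalities
\eqref{e.pinch} are the hypotheses of the $C^\alpha$ Section Theorem for
these two contractions, and the bound follows. Lastly,
$E^u=T\F^u\cap\ker\theta_1$, where $\theta_1$ corresponds to the constant
function $1$.
\end{proof}

For $a\in C^{1+\alpha}$ and $c\in C^\alpha$, define
$$\kappa_a(c)=\int_Mc\,\sigma\wedge d\theta_a ,\qquad\kappa=\kappa_r .$$
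Since $i_Xd\theta_a=0$, formula \eqref{e.pair} gives
\begin{equation}\label{e.kappa}
\int_M\zeta\wedge d\theta_a=\kappa_a(\zeta(X))
\end{equation}
for smooth $\zeta$, and so for all $\zeta\in C^\alpha$. Taking $\zeta=df$
shows that $\kappa_a(Xf)=0$ for smooth $f$. Hence $\kappa_a$ is flow
invariant, and
\begin{equation}\label{e.cob}
\kappa_a(Xf)=0\qquad\text{whenever }f,\,Xf\in C^\alpha ,
\end{equation}
because $(f\circ\varphi_t-f)/t\to Xf$ in $C^\beta$.

\begin{Prop}\label{p.var}
In a smooth family through $X$, the number $\GV$ is $C^1$, with derivative
$2\kappa(\dot r-\theta(\dot X))$. Moreover
\begin{equation}\label{e.c}
\dot r-\theta(\dot X)=\mathcal D\big(\omega(\dot X)\big)+Xf
\end{equation}
for a function $f$ with $f,\,Xf\in C^\alpha$. In particular \eqref{e.var}
holds.
\end{Prop}

\begin{proof}
Keep $Y$ fixed, and write $\theta^\tau$ and $\kappa^\tau$ for the objects
belonging to $X_\tau$, using $\sigma/\sigma(X_\tau)$ in place of $\sigma$.
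The forms $\theta^\tau$ are bounded in $C^\alpha$ and continuous in $C^0$,
so they are continuous in $C^\beta$. By the symmetry of the pairing and
\eqref{e.kappa},
\begin{align*}
\GV(\F_\tau)-\GV(\F_0)
&=\int(\theta^\tau-\theta^0)\wedge d\theta^0
 +\int(\theta^\tau-\theta^0)\wedge d\theta^\tau\\
&=\kappa^0\big(r_\tau-r_0-\theta^\tau(X_\tau-X_0)\big)
 +\kappa^\tau\big(r_\tau-r_0-\theta^0(X_\tau-X_0)\big).
\end{align*}
By Lemma~\ref{l.reg}, $r_\tau$ is $C^{1+\alpha}$ in $(\tau,p)$. So both
arguments, divided by $\tau$, tend to $\dot r-\theta(\dot X)$ in $C^\beta$.
This gives the derivative at $0$. The same formula holds at nearby
parameters, and it is continuous in the parameter.

Now differentiate $L_{X_\tau}\omega_\tau=r_\tau\omega_\tau$ in the sense of
distributions:
$$L_X\dot\omega=\dot r\,\omega+r\,\dot\omega-L_{\dot X}\omega .$$
The right side is $C^\alpha$. Put $f=\dot\omega(U)$ and
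$u=\omega(\dot X)$. The flow expands $U$ at the rate $r$, so
$Xf=(L_X\dot\omega)(U)-rf=\dot r-(L_{\dot X}\omega)(U)$. Since
$d\omega=\theta\wedge\omega$,
$$L_{\dot X}\omega=du+\theta(\dot X)\,\omega-u\,\theta .$$
Evaluating on $U$ gives \eqref{e.c}, and \eqref{e.cob} gives
\eqref{e.var}.
\end{proof}

\section{Critical Points: Proof of Theorem B}\label{s.B}

On a plaque of $\F^u$ the form $\theta$ is exact. Indeed, in coordinates
$(x,t)$ with $X=\partial_t$, it differs from $d\int_0^tr$ by a multiple of
$dx$ whose coefficient is independent of $t$. Write $\theta=d\Theta$ on the
plaque. Then $e^{-\Theta}\omega$ is flow invariant and kills $X$, so it
equals $dA$ for a function $A$ that is constant on orbits. We call $A$ an
\emph{affine parameter}. Up to affine maps of $\mathbb R$, it depends
neither on $\Theta$ nor on $Y$. This is the usual flow invariant affine
structure on unstable leaves. We will show that $X$ is critical exactly
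when the holonomy of $\F$ is M\"obius in affine parameters.

Fix a small smooth flow box, with $X=\partial_t$ and cross section $Q$.
Choose $Y$ to commute with $X$ in the box, and take $\sigma=dt$ there. Then
$r=0$ in the box, and $\omega$ and $\theta$ are pulled back from $Q$. Take
$C^{1+\alpha}$ coordinates $(x,y)$ on $Q$ such that $x$ is constant on the
plaques of $\F$ and $y$ is constant on the plaques of $\F^u$. We may assume
that $Q$ is a rectangle centered at the origin, and that $x$ is an affine
parameter on $\{y=0\}$. Write
$$\omega=e^g\,dx,\qquad\theta=P\,dx+R\,dy,\qquad g,P,R\in C^\alpha .$$
The equation $d\omega=\theta\wedge\omega$ says that $R=\partial_yg$. Define
$$G(x,y)=g(x,y)-g(0,y)-\int_0^xP(x',y)\,dx' .$$
Then $G$ is $C^\alpha$, and $A_y(x)=\int_0^xe^{G(x',y)}dx'$ is an affine
parameter on the plaque at height $y$. By our normalizations, $G$ vanishes
on both axes. Moreover
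$$d\theta=\Omega\,dx\wedge dy,\qquad
\Omega=\partial_x\partial_yG\in C^{\alpha-1}.$$

\begin{Lemm}\label{l.liou}
The derivative \eqref{e.var} vanishes for all $\dot X$ supported in the box
if and only if
\begin{equation}\label{e.liou}
\partial_x\partial_yG=e^G\,k'(y)
\end{equation}
for some $C^\alpha$ function $k$ with $k(0)=0$.
\end{Lemm}

\begin{proof}
Taking $\dot X=uY$ shows that $u=\omega(\dot X)$ can be any smooth function
supported in the box. By continuity, the condition is that
$\kappa(\mathcal Du)=0$ for all $C^{1+\alpha}$ functions $u$ supported
there.

In the box, $U=e^{-g}\partial_x+\ell X$, where $\ell$ is $C^\alpha$ and
$X\ell=0$. With $\rho=e^{G-g}$ we have $\partial_x\rho=-P\rho$, and so
$$\mathcal Du=e^{-g}(\partial_xu-Pu)+X(\ell u)
=e^{-G}\partial_x(\rho u)+X(\ell u).$$
By \eqref{e.cob} the last term does not contribute. Integrating out $t$,
the condition becomes
\begin{equation}\label{e.weak}
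\int_Q e^{-G}\Omega\;\partial_x(\rho u)\,dx\,dy=0
\end{equation}
for all compactly supported $u\in C^{1+\alpha}(Q)$.

Consider the compactly supported $u$ such that $u$ and $\partial_xu$ are
$C^\alpha$. Convolution in the coordinates $(x,y)$ approximates both $u$
and $\partial_xu$ in $C^\beta$. So \eqref{e.weak} holds on this class if
and only if it holds for $u\in C^{1+\alpha}$. Multiplication by $\rho$ is a
bijection of the class. Hence \eqref{e.weak} is equivalent to
$\partial_x(e^{-G}\Omega)=0$. Finally, a distribution in $C^{\alpha-1}$
that is independent of $x$ is the derivative of a $C^\alpha$ function
of $y$.
\end{proof}

Equation \eqref{e.liou} is Liouville's equation with a rough coefficient.
Its classical solution is still the only one.

\begin{Lemm}\label{l.mob}
Let $k$ be $C^\alpha$ with $k(0)=0$, and let $Q$ be so small that
$\abs{xk(y)}\le1$. Then \eqref{e.liou} holds if and only if
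\begin{equation}\label{e.mob}
A_y(x)=\frac{x}{1-\frac12xk(y)} .
\end{equation}
\end{Lemm}

\begin{proof}
A continuous function that vanishes on the axes and is killed by
$\partial_x\partial_y$ is zero. So \eqref{e.liou} is equivalent to
$$G(x,y)=\int_0^x\int_0^ye^{G(x',y')}\,dk(y')\,dx' .$$
By the chain rule, $G_*=-2\log(1-\frac12xk(y))$ solves this equation.
Suppose $G$ does too, and let $n(x)$ be the $C^\alpha$ norm of
$G(x,\cdot)-G_*(x,\cdot)$. This function is bounded, and Young's estimate
gives $n(x)\le C\abs{\int_0^xn}$. By Gronwall's inequality, $G=G_*$. Formula
\eqref{e.mob} is the integrated form of $G=G_*$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Differentiability and \eqref{e.var} were proved in
Proposition~\ref{p.var}.

Suppose that $X$ is critical. By Lemmas~\ref{l.liou} and~\ref{l.mob}, near
every point the affine parameters of nearby unstable plaques are M\"obius
functions of one another under the holonomy of $\F$. Extend each affine
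parameter so that it is constant on the plaques of $\F$. The resulting
submersions form a transverse projective structure.

Conversely, suppose that $\F$ has a transverse projective structure, and
cover $M$ by finitely many of its charts $\pi$. Take four points on a short
strong unstable segment. Their cross ratio computed with $\pi$ is constant
under the flow, and so is their cross ratio computed with an affine
parameter $A$. As $t\to-\infty$ the segment shrinks. The oscillation of
$\log\abs{d\pi/dA}$ on it tends to zero, because $d\pi$, $\omega$ and
$\theta$ are continuous. The two cross ratios are therefore equal, and
$\pi$ is a M\"obius function of $A$.

It follows that in a small box each $A_y$ is a M\"obius function of
$A_0=x$. Since $A_y(0)=0$ and $A_y'(0)=1$, it has the form \eqref{e.mob},
with $k(0)=0$. The function $k$ is $C^\alpha$ because $G$ is. By the two
lemmas, the derivative vanishes when $\dot X$ is supported in a small box.
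The derivative is linear in $\dot X$, so a partition of unity finishes the
proof.
\end{proof}

\section{The Range of $\GV$: Proof of Theorem C}\label{s.C}

Now $X$ is again an arbitrary Anosov vector field. We insert a rapid
oscillation in a thin flow box and find the leading term of \eqref{e.gv}.

\begin{proof}[Proof of Theorem C]
Fix a $C^1$ vector field $Y_0$ tangent to $\F^u$ and transverse to $X$.
Then $[X,Y_0]$ lies in the span of $X$ and $Y_0$. Given $\eps>0$, take for
$Y$ a smooth field so $C^1$ close to $Y_0$ that
\begin{equation}\label{e.Y}
[X,Y]=hY+h_1X+e,\qquad\abs{e}\le\eps,
\end{equation}
with smooth functions $h,h_1$.

Choose a nonperiodic point, and a smooth flow box around its orbit segment,
with coordinates $(x,y,t)$, $0\le t\le1$, and $X=\partial_t$. Arrange that
along the central orbit $\partial_x$ is tangent to $\F^u$ and $\partial_y$
is tangent to $\F$. If $X$ preserves a volume $\mu$, also arrange that
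$i_X\mu=dx\wedge dy$. Take $\sigma=dt$ in the box.

Let $\mathcal B$ be the part of the box where
$\abs{x},\abs{y}\le\varrho$. Let $b(x,y)$ be a fixed nonzero bump function,
rescaled so that it is supported inside this square. Let $\chi(t)$ be a
bump function in $(0,1)$ with integral $1$. Define
\begin{gather*}
H=\delta N^{-2}\,b\cos\big(N(x\pm y)\big),\qquad a=\partial_yH,\\
Z=a\,\partial_x-(\partial_xH)\,\partial_y,\qquad X'=X+\chi Z .
\end{gather*}
We choose $\varrho$ and $\delta$ small, then $\eps\le\varrho^3$, and then
let $N\to\infty$. Constants $C$ are independent of these four parameters.
Constants $C'$ may depend on all but $N$. The symbol $o(1)$ denotes a
quantity that tends to zero with $\varrho$ and $\delta$, uniformly for
large $N$. Primes on $\omega$, $r$, $\theta$ refer to $X'$.

For large $N$, the $C^0$, $C^1$ and $C^2$ norms of $\chi Z$ are at most
$C\delta/N$, $C\delta$ and $C\delta N$. Hence $X'$ is Anosov with uniform
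constants. Lemma~\ref{l.reg}(b) gives
$\norm{\omega'}_{C^1}\le C\delta N$. By \eqref{e.eta} and \eqref{e.Y},
$$r'=-h+h_1\chi\,\omega'(Z)-\omega'(e)+\omega'([Y,\chi Z]).$$
So $\abs{r'}\le C$, and
\begin{equation}\label{e.out}
\abs{dr'}\le C\eps\delta N+C'\qquad\text{outside }\mathcal B .
\end{equation}

Inside $\mathcal B$, write $f_1\approx f_2$ if
$\abs{f_1-f_2}\le o(1)\delta N+C'$. There the weak bundles of $X'$ are
$o(1)$ close to the coordinate planes. Thus
$$dy(Y)=o(1),\qquad\omega'(\partial_y)=o(1),\qquad
dx(Y)\,\omega'(\partial_x)=1+o(1).$$
Differentiate $\omega'([Y,\chi Z])$. The terms in which the derivative
falls on $\omega'$ are at most $C\delta^2N+C'$. The terms that contain
neither a derivative of $\omega'$ nor a second derivative of $Z$ are at
most $C'$. What remains gives
\begin{equation}\label{e.in}
dr'\approx\chi\,(a_{xx}\,dx+a_{xy}\,dy)\qquad\text{in }\mathcal B .
\end{equation}
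In particular $\abs{dr'}$ and $\abs{\theta'}$ are at most $C\delta N+C'$ on
all of $M$.

Next we compute $\theta'$ in $\mathcal B$ from \eqref{e.theta}. The strong
stable direction of $X'$ is spanned by
$\partial_y+o(1)\partial_x+O(1)\partial_t$, and the strong unstable
direction by $\partial_x+o(1)\partial_y+O(1)\partial_t$. During one passage
through $\mathcal B$, the point $(x,y)$ moves by $O(\delta/N)$. So the
second derivatives of $a$ change by $O(\delta^2N)$, and the derivative of
the flow in the variables $(x,y)$ is $I+O(\delta)$. The time spent outside
$\mathcal B$ contributes $\approx0$, by \eqref{e.out}. The time between two
passages tends to infinity as $\varrho\to0$, because the central orbit is
not periodic and $X'=X$ outside $\mathcal B$. By exponential contraction,
the other passages also contribute $\approx0$. Therefore
$$\theta'(\partial_x)\approx a_{xx}\int_0^t\chi,\qquad
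\theta'(\partial_y)\approx-a_{xy}\int_t^1\chi .$$

Now use \eqref{e.gv} in the form
$$\GV(\F')=\int\theta'\wedge dr'\wedge\sigma
+\int r'\,\theta'\wedge d\sigma .$$
The second integral is at most $C'N$. The part of the first that lies
outside $\mathcal B$ is at most $C\eps\delta^2N^2+C'N$. Inside
$\mathcal B$, the leading term of the integrand is
$\chi\,a_{xx}a_{xy}\,dx\wedge dy\wedge dt$, and
$$\iint a_{xx}a_{xy}\,dx\,dy
=\pm\tfrac12\delta^2N^2\iint b^2\,dx\,dy+O(C'N).$$
The box has volume $O(\varrho^2)$, and $\iint b^2$ is a fixed positive
multiple of $\varrho^2$. So all the errors add up to at most
$o(1)\varrho^2\delta^2N^2+C'N$. Fix $\varrho$ and $\delta$ small enough and
let $N\to\infty$. Then $\GV(\F')$ tends to $+\infty$ for one choice of the
sign in $H$, and to $-\infty$ for the other.

The segments $X+\tau\chi Z$, $0\le\tau\le1$, remain $C\delta$ close to $X$
in $C^1$, and $\GV$ is continuous on them by Theorem A. So $\GV$ takes
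every real value. These vector fields preserve $\mu$ if $X$ does. If $X$ is
the Reeb field of a contact form $\xi$, take $\mu=\xi\wedge d\xi$. Then
$X+\tau\chi Z$ spans the kernel of $d(\xi+\tau\chi H\,dt)$, and
$\xi+\tau\chi H\,dt$ is a contact form for large $N$.
\end{proof}

\section{The Second Variation at a Hyperbolic Metric: Proof of Theorem D}
\label{s.D}

Let $M$ be the unit tangent bundle of $S$, with geodesic vector field $X$,
contact form $\sigma$ and Liouville measure $m$. It is oriented by
$-\sigma\wedge d\sigma$. Write $(\cdot,\cdot)$ for the inner product of
$L^2(m)$. The standard frame $X,H,V$ satisfies $[V,X]=H$, $[V,H]=-X$ and
$[X,H]=-V$. With $U_\pm=H\pm V$,
$$[X,U_\pm]=\mp U_\pm,\qquad[U_+,U_-]=-2X,\qquad
d\sigma(U_+,U_-)=2 .$$
Take $Y=U_+$. Then $U=U_+$, $r=1$ and $\theta=\sigma$, so that
$\GV=-m(M)=4\pi^2\chi(S)$. The Casimir operator $\mathcal C=X^2+H^2-V^2$
satisfies
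\begin{equation}\label{e.cas}
U_+U_-=\mathcal C-X^2-X,\qquad U_-U_+=\mathcal C-X^2+X .
\end{equation}
For smooth $a,b$ put $B(a,b)=\langle\theta_a,\theta_b\rangle=\kappa_b(a)$.
This form is symmetric, and it vanishes if either argument is a coboundary.

\begin{Lemm}\label{l.B}
If $a$ has mean zero, then
$\displaystyle B(a,b)=\frac12\int_{-\infty}^\infty
(a\circ\varphi_t,\mathcal Cb)\,dt$.
\end{Lemm}

\begin{proof}
Expanding $B(a,b)=\int\theta_a\wedge d(b\sigma)$ in the frame gives
$$-B(a,b)=(a,b)+\tfrac12\big(\theta_a(U_+),U_-b\big)
-\tfrac12\big(\theta_a(U_-),U_+b\big).$$
Insert \eqref{e.theta} and integrate by parts, using that $U_\pm$ preserve
$m$. The last two terms become
$$-\frac12\int_{-\infty}^0(a\circ\varphi_t,U_+U_-b)\,dt
-\frac12\int_0^\infty(a\circ\varphi_t,U_-U_+b)\,dt .$$
Let $\Gamma(t)=(a\circ\varphi_t,b)$. The geodesic flow mixes exponentially
\cite{Ra2}, so $\Gamma$ and its derivatives decay exponentially. By
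\eqref{e.cas}, the two integrals add up to
$$\int_{-\infty}^\infty(a\circ\varphi_t,\mathcal Cb)\,dt
+\int_{-\infty}^0(\Gamma'-\Gamma'')-\int_0^\infty(\Gamma'+\Gamma'') .$$
The last two terms here sum to $2\Gamma(0)=2(a,b)$, and the lemma follows.
\end{proof}

Given $f_1,f_2\in C^\infty(M)$ and small $\tau=(\tau_1,\tau_2)$, consider
the Finsler metric
$$F_\tau(v)=\abs{v}\,\big(1+\tau_1f_1(v/\abs v)+\tau_2f_2(v/\abs v)\big).$$
Identify its unit tangent bundle radially with $M$. Its geodesic vector
field $X_\tau$ is the Reeb field of its Hilbert form $\sigma_\tau$. Writing
$\partial_i$ for $\partial/\partial\tau_i$, we have
$(\partial_i\sigma)(X)=f_i$ at $\tau=0$.

\begin{Prop}\label{p.hess}
As $\tau\to0$,
$$\partial_i\GV(\F_\tau)
=2\sum_j\tau_j\,B\big(\tfrac12\mathcal Cf_i,\;
\tfrac12\mathcal Cf_j-f_j\big)+o(\abs\tau).$$
\end{Prop}

\begin{proof}
Put $c_i^\tau=\partial_ir_\tau-\theta^\tau(\partial_iX_\tau)$. We claim
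that
\begin{equation}\label{e.mean}
\int c_i^\tau\,\sigma_\tau\wedge d\sigma_\tau=0 .
\end{equation}
Drop the index $\tau$ for a moment, and scale $\omega^u$ so that
$\omega\wedge\omega^u=d\sigma$. Then
$d\omega^u=-\theta\wedge\omega^u$ by Lemma~\ref{l.theta}(c). Since
$\sigma(U)=0$, this gives
$$d(u\,\sigma\wedge\omega^u)=-\mathcal Du\;\sigma\wedge d\sigma$$
for every $C^1$ function $u$. So \eqref{e.mean} follows from \eqref{e.c}.

By Proposition~\ref{p.var} and \eqref{e.mean},
\begin{equation}\label{e.grad}
\partial_i\GV(\F_\tau)
=2\int c_i^\tau\,\sigma_\tau\wedge d(\theta^\tau-\sigma_\tau).
\end{equation}
By Lemma~\ref{l.theta}(a), $\theta^\tau-\sigma_\tau$ is the form
\eqref{e.theta} associated to the field $X_\tau$ and the function
$r_\tau-1$. Since $[U_+,X]=U_+$,
$$r_\tau-1=\omega_\tau\big([U_+,X_\tau-X]\big).$$
The forms $\omega_\tau$ are bounded in $C^{1+\alpha}$ and tend to $\omega$
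in $C^1$. So $r_\tau-1$ is $O(\abs\tau)$ in $C^{1+\alpha}$, and it equals
$\sum_j\tau_j\rho_j+o(\abs\tau)$ in $C^1$. Here
$\rho_j=\omega([U_+,\partial_jX])$ is smooth. Lemma~\ref{l.holder} and
interpolation yield
$$\theta^\tau-\sigma_\tau=\sum_j\tau_j\theta_{\rho_j}+o(\abs\tau)
\qquad\text{in }C^\beta .$$
Also $c_i^\tau\to c_i^0$ in $C^\beta$. Hence \eqref{e.grad} equals
$2\sum_j\tau_jB(c_i^0,\rho_j)+o(\abs\tau)$.

It remains to identify $c_i^0$ and $\rho_i$. Omit the index $i$, and use a
dot for $\partial_i$ at $0$. From $\sigma_\tau(X_\tau)=1$ we get
$\sigma(\dot X)=-f$. With $u=\omega(\dot X)$, the bracket relations give
$\rho=U_+u-f$, so
$$c^0=\rho+f=U_+u .$$
Differentiating $i_{X_\tau}d\sigma_\tau=0$ gives
$i_{\dot X}d\sigma=df-L_X\dot\sigma$. Evaluate this on $U_-$, and put
$w=\dot\sigma(U_-)$:
$$2u=U_-f-(X-1)w .$$
Now $U_+(X-1)=XU_+$. Together with \eqref{e.cas}, this shows that
$c^0-\frac12\mathcal Cf$ is a smooth coboundary. So is
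$\rho-(\frac12\mathcal Cf-f)$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $f_1$ be a nonconstant eigenfunction of the Laplacian of $S$, lifted to
$M$. Then $\mathcal Cf_1=2m_1f_1$ with $m_1<0$.

Let $q$ be a nonzero holomorphic quartic differential, viewed as a function
on $M$, and let $f_2=\operatorname{Re}q$. We have $Vq=4iq$ and
$(X+iH)q=0$. Since $X^2+H^2=(X-iH)(X+iH)+iV$, we get $\mathcal Cq=12q$.
Thus $\mathcal Cf_2=2m_2f_2$ with $m_2=6$.

Both functions have mean zero and are even under $v\mapsto-v$. So $F_\tau$
is reversible. It has negative flag curvature for small $\tau$.

Put $\Var(f)=\int_{-\infty}^\infty(f\circ\varphi_t,f)\,dt$. For smooth $f$
of mean zero, this number is positive unless $f=Xw$ with $w$ smooth
\cite{Ra1,LMM}. By Guillemin and Kazhdan \cite{GK}, if $Xw$ has vertical
Fourier degree at most $n$, then $w$ has degree at most $n-1$, and for
$n=0$ it is constant. This excludes $f_1=Xw$. If $f_2=Xw$, then comparing
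the terms of degree $4$ puts $q$ in the range of $X-iH$. That range is
orthogonal to the kernel of $X+iH$, so $q=0$, a contradiction. Hence
$\Var(f_1)>0$ and $\Var(f_2)>0$.

Lemma~\ref{l.B} gives $B(f_i,f_i)=m_i\Var(f_i)$. It also gives
$B(f_1,f_2)=0$, because $B$ is symmetric and $m_1\ne m_2$. By
Proposition~\ref{p.hess},
$$\partial_i\GV(\F_\tau)=2d_i\tau_i+o(\abs\tau),\qquad
d_i=m_i^2(m_i-1)\Var(f_i),$$
and $d_1<0<d_2$. Consequently
$$\GV(\F_\tau)=4\pi^2\chi(S)+d_1\tau_1^2+d_2\tau_2^2+o(\abs\tau^2).$$
This is a nondegenerate saddle. On each small circle about the origin,
$\GV$ takes values above and below $4\pi^2\chi(S)$, and so it also takes
that value. The gradient is nonzero at all small $\tau\ne0$. By Theorem B,
the corresponding foliations are not transversely projective. By
\cite[Th\'eor\`eme 4.1]{Gh}, they are not $C^{1,1}$.
\end{proof}

\begin{Rmk}
The coefficient $m_i^2(m_i-1)$ is negative for eigenfunctions of the
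Laplacian, in agreement with \eqref{e.mit}. A holomorphic $n$-differential
has $m_i=n(n-1)/2$. The coefficient vanishes for $n=2$, which gives the
directions of Teichm\"uller space, and it is positive for $n\ge3$. These
last directions are not tangent to the space of Riemannian metrics.
\end{Rmk}

\end{document}
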